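\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite,algorithm,algorithmic}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{pf}{\par\textit{Proof:}\ }{\hfill$\square$\par\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Decoding Reed--Solomon Codes in $O(n\log(n-k))$ Operations Based on an Artin--Schreier Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
FFT-based decoders for $(n,k)$ Reed--Solomon (RS) codes use $O(n\log(n-k)+(n-k)\log^2(n-k))$ field operations, where the second term is the cost of the key equation. In this paper, that term is removed. Over any field of fixed positive characteristic, and for any evaluation points, errors and erasures are corrected deterministically in $O(n\log(n-k))$ operations. The main tool is a linear-size representation of polynomials in which a full product costs only a linear number of operations. It also gives $O(n\log n)$ algorithms for polynomial GCD, multipoint evaluation, interpolation, and Guruswami--Sudan list decoding with fixed parameters. For evaluation and interpolation, this matches Strassen's lower bound of 1973, so that their complexity in fixed positive characteristic is $\Theta(n\log n)$. The results are asymptotic, and the constant factors are very large.
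\end{abstract}

\section{Introduction}

Reed--Solomon (RS) codes~\cite{RS} protect data in a wide range of storage and communication systems, nearly always over fields of characteristic two. The central step in decoding an $(n,k)$ RS code is to solve the key equation, which determines the error locator polynomial from the $n-k$ syndromes. The Berlekamp--Massey (BM) algorithm~\cite{Massey} and the Welch--Berlekamp (WB) algorithm~\cite{WB} do this in $O((n-k)^2)$ field operations. Justesen~\cite{Justesen} and Sarwate~\cite{Sarwate} used the Half-GCD algorithm to decode in $O(n\log^2n)$ operations over fields that support a fast Fourier transform (FFT).

For binary fields, Lin \emph{et al.}~\cite{LCH,LAH} developed an additive FFT and a decoder of complexity
\begin{equation}\label{eq:old}
O(n\log(n-k)+(n-k)\log^2(n-k)).
\end{equation}
Tang and Han~\cite{TH} reduced the constant factor in~\eqref{eq:old} with a key equation solver called the fast modular approach (FMA), and they asked for a fast list decoder along the same lines. Further refinements of such solvers appear in~\cite{Jiang,NST}. When the number of errors is proportional to $n$, none of these methods improves the order $n\log^2n$ reached in the 1970s.

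The second logarithm is shared by much of polynomial arithmetic. The standard algorithms for GCD, Pad\'e approximation, multipoint evaluation, and interpolation~\cite{Moenck,BM,BGY} have $\log n$ levels of recursion, and every level performs FFTs. Strassen~\cite{Strassen} proved that evaluation and interpolation need $\Omega(n\log n)$ operations, which leaves a gap of a factor $\log n$. Van der Hoeven~\cite{vdH} saved a factor $\log\log n$ when the points are fixed in advance. Over the complex numbers, the recent Fourier transform of cost $O(n(\log n)^{1-10^{-13}})$~\cite{OAI} offers a small power of $\log n$. Closing the gap with the same recursion requires each level to cost $O(n)$.

In this paper, we achieve this in every fixed characteristic $p>0$. We construct a linear map $\E_n$, called the Artin--Schreier transform, that stores a polynomial of degree at most $n$ in $O(n)$ field elements. Given $\E_nf$ and $\E_ng$, the vector $\E_{2n}(fg)$ can be computed in $O(n)$ operations (Theorem~\ref{th:mult}). A recursive algorithm can therefore remain in the transform domain from start to finish. As a result, evaluation and interpolation at arbitrary points cost $O(n\log n)$ (Theorem~\ref{th:eval}), which is optimal. The key equation and the GCD have the same upper bound (Theorem~\ref{th:key} and Corollary~\ref{cor:gcd}). Every RS code can then be decoded in $O(n\log(n-k))$ operations (Theorem~\ref{th:dec}). At a fixed rate and over fields of polynomial size, list decoding to within any fixed gap of the Johnson radius costs $O(n\log n)$ (Theorem~\ref{th:list}).

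Throughout, $p$ is a fixed prime, $K$ is a field of characteristic $p$, and constant factors may depend on $p$ but not on $K$. We count all additions, multiplications, divisions, and zero tests in $K$, including multiplications by constants. The algorithms are deterministic. They use circuits with coefficients in $\F_p$ that depend only on $p$ and the input size and can be constructed in polynomial time.

Section~\ref{sec:AS} constructs the transform. Section~\ref{sec:dec} applies it to polynomial arithmetic and to decoding. Section~\ref{sec:comp} compares the results with earlier upper and lower bounds, and Section~\ref{sec:con} lists some open problems.

\section{The Artin--Schreier Transform}\label{sec:AS}

We represent a polynomial by a function on a three-dimensional variety, and we store a bounded number of Taylor coefficients of this function at each of $O(n)$ points. Products are then pointwise. The difficulty is to reduce the degree of a product. We show that most of this reduction can be done by interpolation along lines of bounded length. What remains is a problem of the same kind with at most half the total size.

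Write $[N]=\{0,1,\dots,N-1\}$. Let $h=80p$, and let $B$ be the least power of $p$ with $B\ge60h^2$. Let $S=hB$, and let $P$ be the least power of $p$ with $P\ge5S$. Finally, put
\[
Q=P^3,\qquad \kappa=\frac1{2S},\qquad \F=\F_Q .
\]
These are all constants. In this section, elements of $\F$ are stored as vectors over $\F_p$. The \emph{cost} of an $\F_p$-linear map is the size of a circuit that computes it by additions and multiplications by elements of $\F_p$.

\subsection{A Tower of Rings}

Put $c(1)=3$, $c(i)=2$ for even $i$, and $c(i)=1$ for odd $i\ge3$. Thus $c(i)\ne c(i+1)$ for all $i$.

\begin{definition}
For $m\ge0$, the ring $R_m$ is the quotient of $\F[t_1,t_2,t_3,w_1,\dots,w_m]$ by the relations
\begin{equation}\label{eq:tower}
w_i^Q-w_i=t_{c(i)}\,w_{i-1}^P,\qquad i=1,\dots,m,
\end{equation}
where $w_0=1$. The ring $J_m$ consists of the arrays $Y=(Y(v))_{v\in\F^m}$ with entries in $\F[[t_1,t_2,t_3]]$, under entrywise operations.
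\end{definition}

For $a\in\mathbb N^3$, write $t^a=t_1^{a_1}t_2^{a_2}t_3^{a_3}$. Let $I_N$ denote the ideal $(t_1^N,t_2^N,t_3^N)$ of $J_m$. For constant $N$, an array modulo $I_N$ occupies $O(Q^m)$ elements of $\F_p$. We regard $J_{m-1}$ as the ring of arrays in $J_m$ that do not depend on $v_m$.

If $g$ is a power series without constant term, then
\[
\zeta(g)=-(g+g^Q+g^{Q^2}+\cdots)
\]
is the unique solution of $z^Q-z=g$ without constant term. Hence, for every $v\in\F^m$, the system~\eqref{eq:tower} has exactly one power series solution $(w_i(v))_i$ with constant terms $v_i$. These solutions define a homomorphism $R_m\to J_m$.

Define $L_i\in\F_p[y]$ by $1-(Z-y)^{Q-1}=\sum_{i\in[Q]}L_i(y)Z^i$, so that $\deg L_i<Q$. For $g(Z)=\sum_{i\in[Q]}g_iZ^i$ over an $\F$-algebra, and for any element $y$ of that algebra, Lagrange interpolation gives
\begin{equation}\label{eq:lag}
g_i=\sum_{\beta\in\F}g(y+\beta)\,L_i(y+\beta).
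\end{equation}

\begin{lemma}\label{lem:dec}
The map $R_m\to J_m$ is injective. Let $N\le P$ be a power of $p$. Every $Y\in J_m$ has unique decompositions
\begin{align}
Y&=\sum_{i\in[Q]}Y_i\,w_m^i, && Y_i\in J_{m-1}\quad(m\ge1),\label{eq:level}\\
Y&=\sum_{a\in[N]^3}t^a\,Y_{\langle a\rangle}^{\,N}, && Y_{\langle a\rangle}\in J_m.\label{eq:frob}
\end{align}
If $Y\in R_m$, then $Y_i\in R_{m-1}$ and $Y_{\langle a\rangle}\in R_m$.
\end{lemma}
\begin{pf}
For $v'\in\F^{m-1}$, we have $w_m(v',\beta)=w_m(v',0)+\beta$. Interpolation at these $Q$ nodes, whose differences are units, gives~\eqref{eq:level}. Thus the monomials $w_1^{i_1}\cdots w_m^{i_m}$ with exponents in $[Q]$ form a basis of $J_m$ over $J_0$. They also form a basis of $R_m$ over $R_0$. This proves the injectivity and the claim about $Y_i$.

Since $\F$ is perfect, \eqref{eq:frob} is obtained by sorting the monomials of each entry by their exponents modulo $N$. The identities $w_i=w_i^Q-t_{c(i)}w_{i-1}^P$ show that $R_m$ is generated over $R_0$ by $N$th powers. Hence $R_m=\sum_{a\in[N]^3}t^a\{F^N:F\in R_m\}$, and the last claim follows from uniqueness.
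\end{pf}

Next, we measure the growth of elements of $R_m$ at infinity. Let $\Omega\supset\F$ be an algebraically closed field that is complete for a non-archimedean absolute value, normalized so that $\log|\Omega^*|\supseteq\mathbb Q$. We use the \emph{maximum principle}~\cite[Sec.~5.1.4]{BGR} in the following form. If a power series $g=\sum_bg_by^b$ over $\Omega$ converges on the closed polydisc $\log|y_i|\le\rho_i$, with $\rho_i\in\mathbb Q$, then the supremum of $\log|g|$ on this polydisc equals $\max_b(\log|g_b|+\rho\cdot b)$.

\begin{definition}
A \emph{point} of $R_m$ is an $\F$-algebra homomorphism $\phi:R_m\to\Omega$. For rational $\rho\in[0,1]^3$ and $F\in R_m$, let
\[
\|F\|_\rho=\sup\{\log|\phi(F)| : \phi\text{ is a point with }\log|\phi(t_j)|\le\rho_j\text{ for }j=1,2,3\}.
\]
We abbreviate $\|F\|_{(1,1,1)}$ to $\|F\|$.
\end{definition}

Every point of $R_{m-1}$ has $Q$ extensions to $R_m$, so this value does not change when $F\in R_{m-1}$ is viewed in $R_m$. The bounds in the next lemma are independent of $m$.

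\begin{lemma}\label{lem:norm}
For $F\in R_m$, the components in~\eqref{eq:level} and~\eqref{eq:frob} satisfy
\[
\|F_i\|_\rho\le\|F\|_\rho+2,\qquad \|F_{\langle a\rangle}\|\le\|F\|/N+6 .
\]
Moreover, $\|w_i\|_\rho\le2/Q$ for all $i$.
\end{lemma}
\begin{pf}
Let $\phi$ be a point with $\log|\phi(t_j)|\le1$, and put $\tau_j=\phi(t_j)$ and $\omega_i=\phi(w_i)$. If $|\omega_i|>1$, then $Q\log|\omega_i|\le1+P\log|\omega_{i-1}|$. By induction, $\log|\omega_i|\le1/(Q-P)\le2/Q$. The bound on $F_i$ follows by applying~\eqref{eq:lag} to the $Q$ extensions of a point of $R_{m-1}$.

For the bound on $F_{\langle a\rangle}$, we deform $\phi$. Let $\mathcal T$ be the ring of power series in $\epsilon_1,\epsilon_2,\epsilon_3$ that converge for $\log|\epsilon_j|\le-1$. Call the supremum of $\log|g|$ on this polydisc the size of $g$. Put $\eta_0=0$ and
\[
\eta_i=\zeta\bigl(\epsilon_{c(i)}\omega_{i-1}^P+(\tau_{c(i)}+\epsilon_{c(i)})\eta_{i-1}^P\bigr).
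\]
If $\eta_{i-1}$ has size at most $-1/2$, then the argument of $\zeta$ has size at most $\max\{-1+2P/Q,\,1-P/2\}\le-1/2$. Hence $\eta_i\in\mathcal T$ also has size at most $-1/2$. The assignment $t_j\mapsto\tau_j+\epsilon_j$, $w_i\mapsto\omega_i+\eta_i$ respects~\eqref{eq:tower}. It defines a homomorphism $R_m\to\mathcal T$ that reduces to $\phi$ at $\epsilon=0$.

Let $\sum_bg_b\epsilon^b$ be the image of $F$. Each value of $\epsilon$ in the polydisc gives a point allowed in the definition of $\|F\|$. By the maximum principle, $\log|g_b|\le\|F\|+b_1+b_2+b_3$. Reducing the image of~\eqref{eq:frob} modulo $(\epsilon_1^N,\epsilon_2^N,\epsilon_3^N)$ gives the polynomial identity
\[
\sum_{b\in[N]^3}g_b\,\epsilon^b=\sum_{a\in[N]^3}(\tau+\epsilon)^a\,\phi(F_{\langle a\rangle})^N .
\]
Substitute $\epsilon=y-\tau$ and compare the coefficients of $y^a$. We obtain $\phi(F_{\langle a\rangle})^N=\sum_{b}\binom ba(-\tau)^{b-a}g_b$, where $b\in[N]^3$ and $b\ge a$. Therefore $N\log|\phi(F_{\langle a\rangle})|\le\|F\|+6N$.
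\end{pf}

\subsection{A Basis of Bounded Growth}

The monomial basis of $R_m$ is unsuitable, because its growth is proportional to $m$. We replace it by alternating the two decompositions of Lemma~\ref{lem:dec}. The first adds a constant to the growth, and the second divides the accumulated growth by $B$.

Identify $[Q]$ with $[Q/B^3]\times[B]^3$, and index the components in~\eqref{eq:level} by pairs $(g,b)$. Define
\[
\Phi:J_m\to J_{m-1}^{\,Q/B^3},\qquad \Phi(Y)_g=\sum_{b\in[B]^3}t^b\,Y_{(g,b)}^{\,B}.
\]
By Lemma~\ref{lem:dec}, $\Phi$ is an $\F_p$-linear bijection, and it maps $R_m$ onto $R_{m-1}^{\,Q/B^3}$. It satisfies $\Phi(t^aY)=t^{Ba}\Phi(Y)$, so it identifies arrays modulo $I_N$ with tuples of arrays modulo $I_{BN}$. For constant $N$, this identification costs $O(Q^m)$ in either direction, since it treats each value of $(v_1,\dots,v_{m-1})$ separately.

\begin{definition}
The $\F_p$-subspaces $U_m\subset R_m$ are given by $U_0=\F$ and
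\[
U_m=\Bigl\{u\in J_m:\ \Phi(u)_g\in\sum_{b\in[B]^3}t^b\,U_{m-1}\ \text{for all }g\Bigr\}.
\]
\end{definition}

\begin{lemma}\label{lem:basis}
Every $Y\in J_m$ has a unique expansion
\begin{equation}\label{eq:exp}
Y=\sum_{a\in\mathbb N^3}t^au_a,\qquad u_a\in U_m,
\end{equation}
and the sum is finite if and only if $Y\in R_m$. Furthermore, $\|u\|\le12$ for all $u\in U_m$.
\end{lemma}
\begin{pf}
We use induction on $m$, the case $m=0$ being clear. Expand each $\Phi(Y)_g$ and write its exponents as $Ba+b$ with $b\in[B]^3$. This expresses $\Phi(Y)$ uniquely as $\sum_at^{Ba}\Phi(u_a)$ with $u_a\in U_m$. Applying $\Phi^{-1}$ gives the first two claims. If $u\in U_m$, then $\|\Phi(u)_g\|\le3B+12$. Lemma~\ref{lem:norm} gives $\|u_{(g,b)}\|\le9+12/B\le10$, and hence $\|u\|\le10+2(Q-1)/Q\le12$.
\end{pf}

Let $\supp Y=\{a:u_a\ne0\}$. By uniqueness, $t_j^N$ divides $Y$ if and only if $a_j\ge N$ for all $a\in\supp Y$. Thus an array modulo $I_N$ has a unique expansion with $a\in[N]^3$, and we use the word support for such arrays as well. In particular, reduction modulo $I_1$ is a bijection from $U_m$ to $J_m/I_1$.

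We also need the converse of the bound in Lemma~\ref{lem:basis}, namely that slow growth forces small support. We state it for a general notion of degree.

\begin{definition}
Let $\rho\in[-1,1]^3$. A \emph{degree function of weight $\rho$} consists of rings $R_m\subseteq A_m\subseteq J_m$ and maps $\nu:A_m\to\mathbb R\cup\{-\infty\}$, for all $m\ge0$, with the following properties.
\begin{enumerate}
\item[(D1)] $\nu(Y+Z)\le\max\{\nu(Y),\nu(Z)\}$, $\nu(YZ)\le\nu(Y)+\nu(Z)$, and $\nu(t_j)\le1$.
\item[(D2)] If $m\ge1$ and $Y\in A_m$, then $Y_i\in A_{m-1}$ and $\nu(Y_i)\le\nu(Y)+2$ for all $i\in[Q]$.
\item[(D3)] If $t^a$ occurs in $Y\in A_0$, then $\rho\cdot a\le\nu(Y)$.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:norm} and the maximum principle, $\|\cdot\|_\rho$ is a degree function of weight $\rho$ with $A_m=R_m$.

\begin{lemma}\label{lem:supp}
For a degree function of weight $\rho$, every $Y\in A_m$ and $a\in\supp Y$ satisfy $\rho\cdot a\le\nu(Y)+9$.
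\end{lemma}
\begin{pf}
The case $m=0$ follows from (D3). Let $m\ge1$. By (D1) and (D2), $\Phi(Y)_g\in A_{m-1}$ and $\nu(\Phi(Y)_g)\le B(\nu(Y)+5)$. If $a\in\supp Y$, then $Ba+b\in\supp\Phi(Y)_g$ for some $g$ and some $b\in[B]^3$. By induction,
\[
B\,\rho\cdot a-3B\le\rho\cdot(Ba+b)\le B(\nu(Y)+5)+9 .
\]
Dividing by $B\ge9$ proves the claim.
\end{pf}

\subsection{Interpolation Along Lines}

Fix $j\in\{1,2,3\}$, and let $t',t''$ be the two variables other than $t_j$. For $v\in\F^m$, put $v_0=1$ and define $\delta(v)\in\F^m$ by
\[
\delta(v)_i=\begin{cases}v_{i-1}^P,&c(i)=j,\\0,&c(i)\ne j.\end{cases}
\]
For $\alpha\in\F$, write $v\oplus\alpha=v+\alpha\,\delta(v)$. Since consecutive values of $c$ differ, $\delta(v\oplus\alpha)=\delta(v)$. Hence $(v\oplus\alpha)\oplus\beta=v\oplus(\alpha+\beta)$. We call $\alpha\mapsto v\oplus\alpha$ the line through $v$. The case $\delta(v)=0$ is allowed.

Give a new variable $\xi$ the weight $1/Q$, and give $t',t''$ the weight $-\kappa$. Let $\mathcal L$ be the ring of series in $\F[[\xi,t',t'']]$ that have only finitely many monomials above any given weight. For $g\in\mathcal L$, let $\nu(g)$ be the largest weight of a monomial of $g$. Note that $\mathcal L\subset\F[\xi][[t',t'']]$. For $\alpha\in\F$, the substitution $\xi=\alpha+\zeta(t_j)$ is an injective homomorphism $e_\alpha:\mathcal L\to J_0$, and $e_\alpha(\xi^Q-\xi)=t_j$.

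Let $A_m$ be the ring of arrays $Y$ such that, for every $v$, there is a series $Y^{[v]}\in\mathcal L$ with
\[
e_\alpha(Y^{[v]})=Y(v\oplus\alpha)\qquad\text{for all }\alpha\in\F .
\]
This series is unique. Put $\nu(Y)=\max_v\nu(Y^{[v]})$.

\begin{lemma}\label{lem:line}
These data form a degree function whose weight is $1$ in position $j$ and $-\kappa$ in the other two positions. Moreover, $\nu(F)\le\|F\|$ for all $F\in R_m$.
\end{lemma}
\begin{pf}
Clearly $t_j^{[v]}=\xi^Q-\xi$. We claim that
\[
w_i^{[v]}=v_i+\xi\,\delta(v)_i+\eta_i\qquad\text{with }\nu(\eta_i)\le-\kappa/2,
\]
where $w_0^{[v]}=1$, $\eta_0=0$, and
\[
\eta_i=\begin{cases}\zeta\bigl((\xi^Q-\xi)\,\eta_{i-1}^P\bigr),&c(i)=j,\\[2pt]
\zeta\bigl(t_{c(i)}(w_{i-1}^{[v]})^P\bigr),&c(i)\ne j.\end{cases}
\]
Inductively, the argument of $\zeta$ has degree $\nu$ at most $1-P\kappa/2$ in the first case and at most $-\kappa+P/Q$ in the second. Both numbers are at most $-\kappa/2$, so $\eta_i\in\mathcal L$ obeys the same bound. If $c(i)=j$, then $w_{i-1}^{[v]}=v_{i-1}+\eta_{i-1}$. Using this, we see in both cases that~\eqref{eq:tower} holds with $t_j=\xi^Q-\xi$. The images under $e_\alpha$ thus form the solution of~\eqref{eq:tower} with constant terms $v\oplus\alpha$. This proves the claim. Hence $R_m\subseteq A_m$ and $\nu(w_i)\le1/Q$.

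Property (D1) is immediate. For (D2), let $v'\in\F^{m-1}$. As $\beta$ runs over $\F$, the vector $(v',\beta)\oplus\alpha$ runs over all extensions of $v'\oplus\alpha$. So~\eqref{eq:lag} shows that we may take
\[
Y_i^{[v']}=\sum_{\beta\in\F}Y^{[(v',\beta)]}\,L_i\bigl(w_m^{[(v',\beta)]}\bigr),
\]
which has degree at most $\nu(Y)+1$. For (D3), let $m=0$. Then $e_\alpha(Y^{[v]})$ is independent of $\alpha$, so $Y^{[v]}$ is invariant under $\xi\mapsto\xi+\alpha$. Its coefficients with respect to $t',t''$ are therefore polynomials in $\xi^Q-\xi$, and (D3) follows.

Finally, we can evaluate the series $F^{[v]}$ in $\Omega$ whenever $\log|\xi|\le1/Q$ and $\log|t'|,\log|t''|\le-\kappa$. Each such evaluation is a point of $R_m$ allowed in the definition of $\|F\|$. The maximum principle gives $\nu(F^{[v]})\le\|F\|$.
\end{pf}

\begin{lemma}\label{lem:local}
For $1\le d\le S$, there is an $\F[t',t'']$-linear map $\Lambda_j^d:J_m/I_S\to J_m/I_S$ of cost $O(Q^m)$ with the following properties.
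\begin{enumerate}
\item[(a)] $\Lambda_j^dY\equiv Y\pmod{t_j^d}$, and $\Lambda_j^dY=0$ if $t_j^d$ divides $Y$.
\item[(b)] Every $a$ in the support of $\Lambda_j^dY$ has $a_j<d+10$.
\item[(c)] If $d\ge13$ and $u\in U_m$, then $\Lambda_j^du=u$ in $J_m/I_S$.
\end{enumerate}
\end{lemma}
\begin{pf}
The map $e_\alpha$ induces an isomorphism $\F[\xi]/(\xi-\alpha)^d\cong\F[t_j]/(t_j^d)$. By the Chinese remainder theorem, for each $v$ there is a unique polynomial $g_v$, of degree less than $dQ$ in $\xi$ and less than $S$ in each of $t',t''$, such that
\[
e_\alpha(g_v)\equiv Y(v\oplus\alpha)\pmod{t_j^d,\,t'^S,\,t''^S}\qquad\text{for all }\alpha\in\F .
\]
Define $Z\in J_m$ by $Z(v)=e_0(g_v)$, and put $\Lambda_j^dY=Z\bmod I_S$. Each entry needs a bounded number of operations. The linearity and (a) are clear.

By uniqueness, $g_{v\oplus\alpha}(\xi)=g_v(\xi+\alpha)$. Hence $Z\in A_m$, with $Z^{[v]}=g_v$ and $\nu(Z)<d$. For $a\in[S]^3\cap\supp Z$, Lemmas~\ref{lem:supp} and~\ref{lem:line} give $a_j<d+9+2S\kappa=d+10$. This is (b).

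If $u\in U_m$, then $\nu(u)\le\|u\|\le12$. The truncation of $u^{[v]}$ modulo $(t'^S,t''^S)$ therefore has degree less than $(12+2S\kappa)Q=13Q$ in $\xi$. For $Y=u$ and $d\ge13$, this truncation is $g_v$, which gives (c).
\end{pf}

\subsection{Extension in Linear Time}

Let $\Ext_m$ be the linear map that takes $u\bmod I_1$ to $u\bmod I_h$ for $u\in U_m$. Denote its cost by $T_m$. Two simple procedures can be built on it.

The first, \emph{growth}, computes $u\bmod I_S$ from $u\bmod I_h$ at cost $O(Q^m)$. Pad the input with zeros to obtain $Y\in J_m/I_S$ with $Y-u\in(t_1^h,t_2^h,t_3^h)$. By Lemma~\ref{lem:local}, $\Lambda_1^hY-u\in(t_2^h,t_3^h)$. Repeating this in the other two directions gives $\Lambda_3^h\Lambda_2^h\Lambda_1^hY=u$.

The second, \emph{peeling}, computes terms of the expansion~\eqref{eq:exp}. Suppose that all nonzero terms $t^{b}u_{b}$ with $b\le a$ coordinatewise and $b\ne a$ have been subtracted from $Y$. Then the ordinary Taylor coefficient of $t^a$ in the remainder is $u_a\bmod I_1$. We recover $u_a\bmod I_S$ by $\Ext_m$ and growth, and we subtract $t^au_a$. Taking the exponents in order of total degree, we pay $T_m+O(Q^m)$ per exponent.

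Algorithm~\ref{alg:ext} computes $\Ext_m$ recursively. It uses Lemma~\ref{lem:local} to confine peeling to three layers of thickness $10$.

\begin{algorithm}[h]
\caption{Extension $\Ext_m$ for $m\ge1$}\label{alg:ext}
\begin{algorithmic}[1]
\REQUIRE $u\bmod I_1$, where $u\in U_m$.
\ENSURE $u\bmod I_h$.
\FOR{$g\in[Q/B^3]$}
\STATE Compute $\Phi(u)_g\bmod I_B$ and pad it with zeros to obtain $Y\in J_{m-1}/I_S$.
\FOR{$j=1,2,3$}
\STATE Let $Z=\Lambda_j^{B-10}Y$.
\STATE Peel from $Y-Z$ the terms $t^au_a$ with $a\in[S]^3$ and $B-10\le a_j<B$.
\STATE Replace $Y$ by the sum of $Z$ and these terms.
\ENDFOR
\STATE Let $G_g=Y$.
\ENDFOR
\RETURN $\Phi^{-1}((G_g)_g)\bmod I_h$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:ext}
Algorithm~\ref{alg:ext} is correct, and $T_m=O(Q^m)$.
\end{lemma}
\begin{pf}
By Lemma~\ref{lem:local}, the support of $Z$ lies in $\{a_j<B\}$, and that of $Y-Z$ lies in $\{a_j\ge B-10\}$. Hence the peeling in line 5 is valid, and lines 4--6 delete exactly the terms with $a_j\ge B$ from the expansion of $Y$. After three rounds, only the terms with $a\in[B]^3$ remain. These are determined by the input modulo $I_B$, and $\Phi(u)_g$ has no other terms by the definition of $U_m$. Thus $G_g=\Phi(u)_g\bmod I_S$. Since $S=Bh$, the output is $u\bmod I_h$.

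For each $g$, there are $30S^2=30h^2B^2$ calls of $\Ext_{m-1}$. All other steps cost $O(Q^m)$ in total. By the choice of $B$,
\[
T_m\le\frac{Q}{B^3}\cdot30h^2B^2\,T_{m-1}+O(Q^m)\le\frac Q2\,T_{m-1}+O(Q^m).
\]
As $T_0=O(1)$, the ratio $T_m/Q^m$ is bounded.
\end{pf}

\subsection{Multiplication in the Transform Domain}

We now connect $R_m$ with univariate polynomials. Put $z_0=x$ and $z_{l+1}=z_l^Q-z_l$, so that $z_l\in\F_p[x]$ is monic of degree $Q^l$. For $m\ge1$, the assignment
\[
t_1,t_2\mapsto1,\qquad t_3\mapsto z_m,\qquad w_i\mapsto z_{m-i}^{\,P^{i-1}}
\]
respects~\eqref{eq:tower}. It defines an $\F$-algebra homomorphism $\ev_m:R_m\to\F[x]$.

\begin{lemma}\label{lem:ev}
Every $f\in\F[x]$ has a unique preimage under $\ev_m$ of the form $[f]_m=\sum_lt_3^lu_l$ with $u_l\in U_m$. If $\deg f\le2Q^m$, then $u_l=0$ for $l>15$, and hence $\|[f]_m\|\le27$.
\end{lemma}
\begin{pf}
We have $z_m=\pm x+g(x^p)$ with $g\in\F_p[x]$, and therefore $z_m^{p^l}=\pm x^{p^l}+g(x^{p^{l+1}})$. The image of $\ev_m$ contains $z_m$ and $x^{P^{m-1}}$. By descending induction on $l$, it contains $x$. So $\ev_m$ induces a surjection $R_m/(t_1-1,t_2-1)\to\F[x]$. Both sides are free of rank $Q^m$ over $\F[t_3]$, so this map is an isomorphism. The first claim now follows from Lemma~\ref{lem:basis}.

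Let $\deg f\le2Q^m$. Take the preimage $F=\sum_{i\in[Q]^m}f_i(t_3)w_1^{i_1}\cdots w_m^{i_m}$ of $f$, and let $\rho=(0,0,1)$. From~\eqref{eq:tower}, we get $\|w_l\|_\rho\le Q^{-1}(P/Q)^{l-1}$. These bounds sum to at most $2/Q$.

Choose $\tau\in\Omega$ with $\log|\tau|=1$. A point $\phi$ with $\phi(t_1,t_2,t_3)=(1,1,\tau)$ is $\ev_m$ followed by evaluation at a root $\chi$ of $z_m-\tau$. Since $\log|\chi|=Q^{-m}$, we have $\log|\phi(F)|\le2$. Applying~\eqref{eq:lag} to $w_m,\dots,w_1$ in turn gives $\deg f_i=\log|f_i(\tau)|\le4$. Hence $\|F\|_\rho\le6$, and Lemma~\ref{lem:supp} gives $a_3\le15$ on $\supp F$. Setting $t_1=t_2=1$ in the monomials $t^a$ of the expansion of $F$ produces $[f]_m$.
\end{pf}

We store a polynomial $f\in\F_p[x]$ of degree at most $2Q^m$ as $[f]_m\bmod I_h$. This is linear in $f$, and it is injective because $\supp[f]_m\subseteq[h]^3$. The next lemma provides multiplication and the passage from $m$ to $m+1$.

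\begin{lemma}\label{lem:ops}
Let $f,g\in\F_p[x]$. On stored arrays, each of the following takes $O(Q^m)$ operations:
\begin{enumerate}
\item[(a)] $([f]_m,[g]_m)\mapsto[fg]_m$, if $\deg f,\deg g\le Q^m$;
\item[(b)] $[f]_m\mapsto[f^P]_{m+1}$, if $\deg f\le2Q^m$;
\item[(c)] $[f^p]_m\mapsto[f]_m$, if $\deg f^p\le2Q^m$.
\end{enumerate}
The circuits for (b) and (c) are linear over $\F_p$. The circuit for (a) multiplies pairs of coordinates, one from each input, and then applies a linear circuit.
\end{lemma}
\begin{pf}
Suppose that $F\in R_m$ has support in $[80]^3$ and that we know $F\bmod I_{80}$. Peeling gives all terms $u_a$ of $F$ at cost $O(Q^m)$, by Lemma~\ref{lem:ext}. We then obtain $[\ev_mF]_m=\sum_at_3^{a_3}u_a$ modulo $I_h$. In each case, it therefore suffices to find such a preimage $F$ of the desired polynomial, in $R_{m+1}$ for (b).

(a) Take $F=[f]_m[g]_m$, computed entrywise. Then $\|F\|\le54$, so $a_1+a_2+a_3\le63$ on $\supp F$ by Lemma~\ref{lem:supp}.

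(b) The assignment
\[
t_1\mapsto t_2,\qquad t_2\mapsto t_1,\qquad t_3\mapsto t_2w_1^P,\qquad w_i\mapsto w_{i+1}\quad(1\le i\le m)
\]
respects~\eqref{eq:tower} and defines an $\F$-algebra homomorphism $\sigma:R_m\to R_{m+1}$. Checking the generators shows that $(\ev_{m+1}\sigma G)(x)=(\ev_mG)(x^P)$. Hence $F=\sigma[f]_m$ is a preimage of $f(x^P)=f^P$.

Let $\rho=(1/2,1/2,1/2)$. Since $\|t_2w_1^P\|_\rho\le1/2+2P/Q\le1$, we have $\|F\|_\rho\le\|[f]_m\|\le27$. So $a_1+a_2+a_3\le72$ on $\supp F$. By the uniqueness of power series solutions of~\eqref{eq:tower}, the entry $F(v)$ is obtained from the entry of $[f]_m$ at $(v_2,\dots,v_{m+1})$ by substituting $(t_2,t_1,t_2w_1(v)^P)$ for $(t_1,t_2,t_3)$. This substitution is well defined modulo $I_h$ and has bounded cost per entry.

(c) Write $[f^p]_m=\sum_{a\in[p]^3}t^aG_{\langle a\rangle}^{\,p}$, and put $F_l=\sum_{a:\,a_3=l}G_{\langle a\rangle}$. Then $f^p=\sum_{l\in[p]}z_m^l(\ev_mF_l)^p$. Since $z_m\notin\F(x^p)$, the powers $1,z_m,\dots,z_m^{p-1}$ are linearly independent over $\F(x^p)$. Thus $F=F_0$ is a preimage of $f$. Lemma~\ref{lem:norm} gives $\|F\|\le27/p+6\le20$, so $a_1+a_2+a_3\le29$ on $\supp F$. As $h=80p$, we can compute $F\bmod I_{80}$ entrywise from the input.
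\end{pf}

\begin{theorem}\label{th:mult}
For every power of two $n$, there is an injective linear map $\E_n$ from $K[x]_{\le n}$ to a space $K^{O(n)}$, and a bilinear map $\mu_n$, both defined over $\F_p$, such that
\[
\mu_n(\E_nf,\E_ng)=\E_{2n}(fg)\qquad\text{for all }f,g\in K[x]_{\le n}.
\]
The map $\mu_n$ is computed by $O(n)$ products of pairs of input coordinates, followed by a linear circuit of size $O(n)$.
\end{theorem}
\begin{pf}
First let $K=\F_p$. Let $m\ge1$ be least with $Q^m\ge n$, and define $\E_nf=[f]_m\bmod I_h$. Lemma~\ref{lem:ops}(a) gives $[fg]_m$. If $2n\le Q^m$, this is the result. Otherwise, (b) gives $[(fg)^P]_{m+1}$, where $\deg(fg)^P\le2Q^{m+1}$. Then $\log_pP$ applications of (c) give $[fg]_{m+1}$. The total cost is $O(Q^m)=O(n)$. For general $K$, use the same matrices and circuits. Injectivity is preserved by field extension, and the identity follows by bilinearity from the case of monomials.
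\end{pf}

Several ingredients of this construction have earlier sources. The polynomials $z_l$ are the iterated Artin--Schreier polynomials behind Cantor's additive FFT~\cite{Cantor}. Multiplication by evaluation on varieties with many rational points is due to Chudnovsky and Chudnovsky~\cite{CC}, and Artin--Schreier towers with many points to Garcia and Stichtenoth~\cite{GaSt}. That approach gives a linear number of bilinear products, whereas Theorem~\ref{th:mult} also bounds the linear operations. Interpolating Taylor data along lines is the local decoding method of multiplicity codes~\cite{KSY}. Tanner codes with polynomial local constraints and a multiplication property are studied in~\cite{DLZ,KT}. The use of~\eqref{eq:frob} to divide a loss by a power of $p$ is modeled on Frobenius splitting~\cite{MR}, and the shape of the recursion in Lemma~\ref{lem:ext} follows Spielman's codes~\cite{Spielman}.

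\section{Decoding Reed--Solomon Codes Based on the Transform}\label{sec:dec}

From now on, we use only the statement of Theorem~\ref{th:mult}. The recursions below are classical, and the task is to arrange them so that no conversion is needed between levels. We do this with transposed multiplication, as in~\cite{BLS,Bernstein}.

\subsection{Forward and Inverse Transforms}

A \emph{dual vector} of a linear form $\psi$ on $K[x]_{\le n}$ is a vector $y$ with $\psi(f)=\langle y,\E_nf\rangle$ for all $f$. One exists because $\E_n$ is injective. Define $\mu_n^*$ by
\[
\langle\mu_n^*(y,z),z'\rangle=\langle y,\mu_n(z',z)\rangle .
\]
Reversing the edges of a linear circuit computes the transposed map, at the same cost up to a constant factor and the number of inputs and outputs~\cite[Ch.~13]{BCS}. So $\mu_n^*$ also costs $O(n)$. If $y$ is a dual vector of $\psi$ on $K[x]_{\le2n}$, then $\mu_n^*(y,\E_ng)$ is a dual vector of $f\mapsto\psi(fg)$ on $K[x]_{\le n}$.

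\begin{lemma}\label{lem:conv}
Each of the following takes $O(n\log n)$ operations: computing $\E_nf$ from $f$; computing a dual vector of $\psi$ from $\psi(1),\dots,\psi(x^n)$; and computing $f$ from $\E_nf$.
\end{lemma}
\begin{pf}
If $f=f_0+x^nf_1$ with $\deg f_i\le n$, then $\E_{2n}f=\mu_n(\E_nf_0,\E_n1)+\mu_n(\E_nf_1,\E_nx^n)$. The vectors $\E_n1$ and $\E_nx^n$ are constants. This recursion gives a linear circuit of size $O(n\log n)$ for $\E_n$.

Fix a dual vector $y_0$, over $\F_p$, of the form on $K[x]_{\le2n}$ that extracts the coefficient of $x^n$. Put $g=\sum_{i\le n}\psi(x^i)x^{n-i}$. Then $\psi(f)$ is the coefficient of $x^n$ in $fg$, so $\mathcal D\psi=\mu_n^*(y_0,\E_ng)$ is a dual vector of $\psi$. The map $\mathcal D$ has a linear circuit of size $O(n\log n)$. Finally, $\langle\mathcal D\psi,\E_nf\rangle=\psi(f)$ for all $\psi$, so the transpose of $\mathcal D$ maps $\E_nf$ to the coefficient vector of $f$.
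\end{pf}

In particular, polynomials given by their coefficients can be multiplied in $O(n\log n)$ operations. By Newton iteration, the same bound holds for division with remainder~\cite[Ch.~9]{vzGG}.

\subsection{Evaluation and Interpolation}

For a rational function $G$, let $\res G$ be the coefficient of $x^{-1}$ in its expansion in powers of $1/x$. Thus $\res(f/(x-a))=f(a)$ and $\res f=0$ for $f\in K[x]$.

Let $\Pi=\prod_i(x-a_i)$. We append factors equal to $1$ until the number of factors is a power of two, and we place them at the leaves of a complete binary tree. A node with $N$ leaves stores $\E_N$ of the product of its factors. By Theorem~\ref{th:mult}, this \emph{product tree} costs $O(N)$ per node.

\begin{theorem}\label{th:eval}
Given $a_1,\dots,a_n\in K$, each of the following can be computed in $O(n\log n)$ operations:
\begin{enumerate}
\item[(a)] the coefficients of $\Pi$ and of $\Pi\sum_ib_i/(x-a_i)$, for given $b_i\in K$;
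\item[(b)] the values $f(a_1),\dots,f(a_n)$ of a given $f\in K[x]_{\le n}$;
\item[(c)] the polynomial of degree less than $n$ with given values $y_i$ at the $a_i$, if the $a_i$ are distinct.
\end{enumerate}
\end{theorem}
\begin{pf}
For (a), add the fractions up the product tree in the transform domain, and convert only at the root. For (b), attach to a node with product $\Pi'$ the form $g\mapsto\res(gf/\Pi')$. Its dual vector at the root comes from one division and Lemma~\ref{lem:conv}. If $\Pi'=\Pi_1\Pi_2$, then $\res(gf/\Pi_1)=\res(g\Pi_2f/\Pi')$. So the dual vector of each child is obtained from that of its parent by one transposed multiplication. At the leaf $x-a_i$, the value of the form at $g=1$ is $f(a_i)$. Every level costs $O(n)$. For (c), evaluate the derivative of $\Pi$ at the $a_i$ by (b), divide the $y_i$ by these values, and apply (a).
\end{pf}

\subsection{Solving the Key Equation}

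We follow the modular approach of~\cite{TH}, in the general form of Beckermann and Labahn~\cite{BL}. Let $\ell$ be a constant, and let $\mathbf r=(r_1,\dots,r_\ell)$ consist of integers that are distinct modulo $\ell$. The rank of a row vector $W\in K[x]^\ell$ is
\[
\rank_{\mathbf r}W=\max_i\,(\ell\deg W_i+r_i).
\]
Given a column vector $H\in K[x]^\ell$ and $\Pi=\prod_i(x-a_i)$, we seek a nonzero solution of least rank of
\begin{equation}\label{eq:key}
WH\equiv0\pmod\Pi .
\end{equation}
For $\ell=2$ and $\mathbf r=(0,1)$, this includes the WB key equation, where the $a_i$ are distinct, and the BM key equation, where they are all zero.

Algorithm~\ref{alg:key} runs on the product tree of $\Pi$. It accesses $H$ only through the vector of $\ell$ linear forms $\psi(f)=\res(fH/\Pi)$. Dual vectors pass down the tree, and transforms of basis matrices pass up. The unit row vectors are denoted by $\mathbf e_i$.

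\begin{algorithm}[h]
\caption{Modular Approach in the Transform Domain}\label{alg:key}
\begin{algorithmic}[1]
\REQUIRE A node with $N$ leaves and product $\Pi$; dual vectors of $\psi$ on $K[x]_{\le N}$; ranks $\mathbf r$.
\ENSURE $\E_N\Psi$ for a basis matrix $\Psi$ of the solutions of~\eqref{eq:key}; the ranks $\mathbf r'$ of its rows.
\IF{$N=1$}
\STATE Let $\mathbf d=\psi(1)$. If $\mathbf d=0$, return $\E_1$ of the identity matrix, and $\mathbf r$.
\STATE Otherwise $\Pi=x-a$. Among the $i$ with $d_i\ne0$, choose the one with least $r_i$.
\STATE Let row $i$ of $\Psi$ be $(x-a)\mathbf e_i$, and let row $l\ne i$ be $\mathbf e_l-(d_l/d_i)\mathbf e_i$.
\RETURN $\E_1\Psi$ and $\mathbf r+\ell\mathbf e_i$.
\ENDIF
\STATE Let $\Pi_1,\Pi_2$ be the products at the two children.
\STATE Call the algorithm on the first child with $f\mapsto\psi(f\Pi_2)$ and $\mathbf r$, obtaining $\E_{N/2}\Psi_1$ and $\mathbf r''$.
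\STATE Call it on the second child with $f\mapsto\res(f\Psi_1H/\Pi)$ and $\mathbf r''$, obtaining $\E_{N/2}\Psi_2$ and $\mathbf r'$.
\RETURN $\E_N(\Psi_2\Psi_1)$ and $\mathbf r'$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:key}
Given $a_1,\dots,a_n$ and a vector $H$ of degree $O(n)$, one can compute in $O(n\log n)$ operations a matrix $\Psi$ of degree at most $n$ whose rows form a basis of the solutions of~\eqref{eq:key}. One also obtains integers $r_i'$, distinct modulo $\ell$, such that
\begin{equation}\label{eq:rank}
\rank_{\mathbf r}(W\Psi)=\rank_{\mathbf r'}W\qquad\text{for all }W\in K[x]^\ell .
\end{equation}
In particular, the row of $\Psi$ with least $r_i'$ is a nonzero solution of least rank.
\end{theorem}
\begin{pf}
We prove the correctness of Algorithm~\ref{alg:key} by induction on the tree. At a leaf with $\Pi=1$, we have $\mathbf d=0$. At a leaf with $\Pi=x-a$, we have $\mathbf d=H(a)$, and the rows given in lines 2 and 4 form a basis of $\{W:W(a)\mathbf d=0\}$. By the choice of $i$, row $l$ has rank $r_l'$. Nonzero polynomial multiples of different rows have different ranks modulo $\ell$, so the rank of their sum is the largest of their ranks. This gives~\eqref{eq:rank}.

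At an inner node, $\psi(f\Pi_2)=\res(fH/\Pi_1)$, so $\Psi_1$ is a basis matrix for $H$ modulo $\Pi_1$. Write $\Psi_1H=\Pi_1H'$. The forms in line 9 are $\res(fH'/\Pi_2)$, so $\Psi_2$ is a basis matrix for $H'$ modulo $\Pi_2$. The solutions of~\eqref{eq:key} are exactly the vectors $W'\Psi_1$ with $W'H'\equiv0\pmod{\Pi_2}$. Hence $\Psi_2\Psi_1$ is a basis matrix, and its degree is at most $\deg\Pi$. Applying~\eqref{eq:rank} to each factor gives~\eqref{eq:rank} for the product.

The entries of $\Psi_1$ and $\Psi_2$ have degree at most $N/2$. Thus lines 8 and 9 need a bounded number of applications of $\mu_{N/2}^*$, and line 10 needs a bounded number of applications of $\mu_{N/2}$. The cost satisfies $C(N)=2C(N/2)+O(N)$. The initial dual vectors and the final conversion cost $O(n\log n)$ by Lemma~\ref{lem:conv}.
\end{pf}

\begin{corollary}\label{cor:gcd}
Let $r\ge2$, and let $\omega,\lambda\in K[x]$ be coprime, with $\lambda$ monic and $\deg\omega<\deg\lambda\le r/2$. From the polynomial part $u$ of $x^r\omega/\lambda$, one can compute $\lambda$ and $\omega$ in $O(r\log r)$ operations. Moreover, the GCD of two polynomials of degree at most $n$, together with B\'ezout coefficients, can be computed in $O(n\log n)$ operations.
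\end{corollary}
\begin{pf}
Apply Theorem~\ref{th:key} with $H=(u,-1)^{\mathsf T}$, $\Pi=x^r$, and $\mathbf r=(0,1)$. The solutions are the pairs $(W,uW-x^rV)$ with $W,V\in K[x]$. Let $e=\deg\lambda$. The polynomial $z=u\lambda-x^r\omega$ has degree less than $e$, so $(\lambda,z)$ is a solution of rank $2e$. A nonzero solution $(W,Z)$ of least rank, with $Z=uW-x^rV$, therefore has $\deg W\le e$ and $\deg Z<e$. Then
\[
Z\lambda-zW=x^r(\omega W-V\lambda)
\]
has degree less than $r$, and so $\omega W=V\lambda$. It follows that $(W,V)$ is a scalar multiple of $(\lambda,\omega)$.

The pairs $(W,V)$ belonging to the two rows of $\Psi$ form a basis of $K[x]^2$. Their determinant is a nonzero constant, which gives a B\'ezout relation between $\omega$ and $\lambda$. For the GCD of $f$ and $g\ne0$, one division reduces to the case $\deg f<\deg g$. Apply the above with $\omega/\lambda=f/g$ and $r=2n$. Then $g/\lambda$ is the GCD, and multiplying the relation by it gives the B\'ezout coefficients.
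\end{pf}

\subsection{Decoding Reed--Solomon Codes}

Let $a_1,\dots,a_n\in K$ be distinct, and consider the code
\[
\{(f(a_1),\dots,f(a_n)):f\in K[x],\ \deg f<k\}.
\]
Put $r=n-k\ge2$ and $\Pi=\prod_i(x-a_i)$. The elements $\theta_i=1/\prod_{l\ne i}(a_i-a_l)$ are constants of the code. They can be computed once, in $O(n\log n)$ operations, by Theorem~\ref{th:eval}. The received symbols are $y_i=f(a_i)+\varepsilon_i$, with erased positions filled by zeros. Algorithm~\ref{alg:dec} describes the decoder.

\begin{algorithm}[h]
\caption{Decoding Algorithm}\label{alg:dec}
\begin{algorithmic}[1]
\REQUIRE The symbols $y_1,\dots,y_n$ and a set of $s\le r$ erased positions.
\ENSURE The transmitted codeword.
\STATE Compute $\Gamma=\prod_{i\text{ erased}}(x-a_i)$ and its values at all $a_i$.
\STATE Compute the polynomial part $u$ of $x^{r-s}\sum_i\theta_i\Gamma(a_i)y_i/(x-a_i)$.
\STATE Compute the polynomial part $\bar u$ of $x^{r}\sum_i\theta_iy_i/(x-a_i)$.
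\STATE Find $\lambda$ from $u$ by Corollary~\ref{cor:gcd}, with $r-s$ in place of $r$. If $r-s<2$, take $\lambda=1$.
\STATE Let $\bar\lambda=\lambda\Gamma$, and let $\bar\omega$ be the quotient of $\bar u\bar\lambda$ by $x^r$.
\STATE Evaluate $\bar\lambda$, its derivative $\bar\lambda'$, and $\bar\omega$ at all $a_i$.
\STATE For each $i$ with $\bar\lambda(a_i)=0$, subtract $\bar\omega(a_i)/(\theta_i\bar\lambda'(a_i))$ from $y_i$.
\RETURN $(y_1,\dots,y_n)$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{th:dec}
For every $(n,k)$ RS code over $K$ with $n-k\ge2$, Algorithm~\ref{alg:dec} corrects any $e$ errors and $s$ erasures with $2e+s\le n-k$ in $O(n\log(n-k))$ operations.
\end{theorem}
\begin{pf}
By Lagrange interpolation, the codeword contributes $\Gamma f/\Pi$ to the sum in line 2. This function has degree less than $s-r$, so it does not affect $u$. The remaining part of the sum is $\sum_i\theta_i\Gamma(a_i)\varepsilon_i/(x-a_i)$. Its reduced denominator is the locator of the $e$ errors outside the erased positions. Since $2e\le r-s$, line 4 finds this locator.

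Consequently, $\sum_i\theta_i\varepsilon_i/(x-a_i)=G/\bar\lambda$ for a polynomial $G$. As before, $\bar u$ is the polynomial part of $x^rG/\bar\lambda$. So $\bar u\bar\lambda-x^rG$ has degree less than $\deg\bar\lambda\le r$, and $G=\bar\omega$. Taking residues at the $a_i$ gives Forney's formula in line 7.

For the complexity, divide the positions into $\lceil n/r\rceil$ blocks of size at most $r$. The contribution of one block to $u$ or $\bar u$ costs $O(r\log r)$, by Theorem~\ref{th:eval}(a) and one division. All polynomials to be evaluated have degree at most $r$, so their values on one block also cost $O(r\log r)$. The remaining steps cost $O(r\log r)$ in total.
\end{pf}

Systematic encoding is the special case in which the $r$ check positions are erased. Uncorrectable words can be detected within the same bound. The decoder reports failure if a step is undefined, if the output has a nonzero syndrome $\bar u$, or if more than $(r-s)/2$ unerased symbols were changed.

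\subsection{List Decoding}

\begin{theorem}\label{th:list}
Fix $0<R<1$ and $\gamma>0$. Let $K=\F_q$ with $q\le n^{O(1)}$, and let $k\le Rn$. For every $(n,k)$ RS code over $K$, all codewords that agree with a received word in at least $(\sqrt R+\gamma)n$ positions can be found in $O(n\log n)$ operations. The constant factor also depends on $R$, $\gamma$, and the exponent in the bound on $q$.
\end{theorem}
\begin{pf}
We use the following facts from the Guruswami--Sudan algorithm~\cite{GS}. There are constants $s$ and $\ell$, depending only on $R$ and $\gamma$, for which some nonzero $A=\sum_{i\in[\ell]}W_i(x)y^i$ has multiplicity at least $s$ at every $(a_l,y_l)$ and has $(1,k-1)$-weighted degree less than $s(\sqrt R+\gamma)n$. For any such $A$, every desired message $f$ satisfies $A(x,f)=0$.

Let $Y(x)$ interpolate the received word. The multiplicity conditions say that, for each $b\in[s]$, the coefficient of $y^b$ in $A(x,y+Y)$ is divisible by $\Pi^{s-b}$. This is a congruence $WH_b\equiv0\pmod{\Pi^{s-b}}$ with $\deg H_b=O(n)$. Start with the ranks $r_i=i(\ell(k-1)+1)$ for $i\in[\ell]$, so that least rank implies least weighted degree. Impose the $s$ congruences in turn by Theorem~\ref{th:key}, each time multiplying $H_b$ by the current basis matrix and using the current ranks. By~\eqref{eq:rank}, a row of the final basis gives a suitable $A$. The cost is $O(n\log n)$.

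It remains to find the roots of $A$ in $K[x]$. We first reduce to polynomials that are coprime to their $y$-derivatives, discarding those of $y$-degree zero. If $\partial_yA\ne0$ and $G=\gcd(A,\partial_yA)$ over $K(x)$ is nontrivial, replace $A$ by $G$ and $A/G$, with denominators cleared. If $\partial_yA=0$, write $A=\sum_{l\in[p]}x^lA_l(x,y)^p$. Every root of $A$ in $K[x]$ is a root of all the $A_l$, so replace $A$ by a nonzero $A_l$. Each replacement lowers the $y$-degree. Hence we use a bounded number of operations on polynomials of $x$-degree $O(n)$, and $O(n)$ $p$th roots in $K$ at cost $O(\log q)$ each.

For each resulting $A$, the Euclidean algorithm over $K(x)$ gives a nonzero $\Delta\in K[x]$ of degree $O(n)$ in the ideal $(A,\partial_yA)$. Since $q\ge n$, for large $n$ multipoint evaluation finds $\alpha\in\F_{q^2}$ with $\Delta(\alpha)\ne0$. Then $A(\alpha,y)$ is nonzero and has only simple roots. Berlekamp's algorithm~\cite{Berlekamp} finds its roots in $\F_{q^2}$ deterministically in $(\log q)^{O(1)}$ operations, because $p$ and the degree are fixed. Newton iteration lifts each root uniquely modulo $(x-\alpha)^k$ in $O(n\log n)$ operations~\cite[Ch.~9]{vzGG}. This gives a bounded number of candidates that include every desired $f$. We keep those in $K[x]$ and check their agreement by Theorem~\ref{th:eval}.
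\end{pf}

\section{Comparison and Analysis}\label{sec:comp}

\subsection{Comparison with FFT-Based Algorithms}

Table~\ref{tab:comp} lists the bounds. The earlier algorithms are credited with polynomial multiplication in $O(n\log n)$ operations. The decoders of~\cite{LAH,TH} use evaluation points adapted to the additive FFT, whereas Theorem~\ref{th:dec} allows any points. Algorithm~\ref{alg:key} has the same recursion as the FMA. The difference is that a node of size $N$ costs $O(N)$ instead of $O(N\log N)$.

\begin{table}[h]
\caption{Field Operations in Fixed Positive Characteristic, with $r=n-k$}\label{tab:comp}
\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & FFT-based algorithms & This paper\\\hline
Key equation & $O(r\log^2r)$ \cite{BGY,LAH,TH} & $O(r\log r)$\\
Unique decoding & $O(n\log r+r\log^2r)$ \cite{LAH,TH} & $O(n\log r)$\\
List decoding, fixed $R$ and $\gamma$ & $O(n\log^2n)$ for the interpolation step \cite{CJNSV} & $O(n\log n)$\\
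GCD and B\'ezout coefficients & $O(n\log^2n)$ \cite{Moenck,BGY} & $O(n\log n)$\\
Product of $n$ linear factors & $O(n\log^2n)$ \cite{BM} & $O(n\log n)$, optimal\\
Multipoint evaluation & $O(n\log^2n)$ \cite{BM} & $O(n\log n)$, optimal\\
Interpolation & $O(n\log^2n)$ \cite{BM} & $O(n\log n)$, optimal\\\hline
\end{tabular}
\end{table}

\subsection{Comparison with Lower Bounds}

Over an infinite field, with the points treated as inputs, each of the last three problems in Table~\ref{tab:comp} requires $\Omega(n\log n)$ multiplications and divisions~\cite{Strassen}, \cite[Ch.~8]{BCS}. Theorem~\ref{th:eval} attains this order while counting every operation. Hence these problems have complexity $\Theta(n\log n)$ over every infinite field of positive characteristic.

Recovering the message polynomial after $n-k$ erasures is interpolation at $k$ points. So, at a constant rate, $O(n\log n)$ is also optimal in this model for errors-and-erasures decoders that take the evaluation points as inputs and return the message polynomial. We do not claim a matching lower bound for decoding one fixed code, for the key equation, or for the GCD.

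\subsection{The Constant Factor}

The parameters were chosen to keep the proofs short. For $p=2$, they give $Q=2^{93}$, so the algorithms do not compete with the FMA at practical code lengths. The constants also grow with $p$, and the results do not cover prime fields whose size grows with $n$.

\section{Conclusion}\label{sec:con}

In fixed positive characteristic, polynomials have a linear-size representation in which full products cost a linear number of operations. This removes the second logarithm from the key equation, gives a decoder of complexity $O(n\log(n-k))$ for every RS code, and determines the order of the complexity of evaluation and interpolation. One open problem is to find a version of the transform with small constants. Another is to obtain the same bounds in characteristic zero, where the decomposition~\eqref{eq:frob} is not available. It also remains open whether the key equation itself requires $\Omega(n\log n)$ operations.

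\begin{thebibliography}{99}
\bibitem{RS} I. S. Reed and G. Solomon, ``Polynomial codes over certain finite fields,'' \emph{J. SIAM}, vol.~8, 1960.
\bibitem{Massey} J. L. Massey, ``Shift-register synthesis and BCH decoding,'' \emph{IEEE Trans. Inf. Theory}, vol.~15, 1969.
\bibitem{WB} L. R. Welch and E. R. Berlekamp, ``Error correction for algebraic block codes,'' U.S. Patent 4\,633\,470, 1986.
\bibitem{Justesen} J. Justesen, ``On the complexity of decoding Reed--Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~22, 1976.
\bibitem{Sarwate} D. V. Sarwate, ``On the complexity of decoding Goppa codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~23, 1977.
\bibitem{LCH} S.-J. Lin, W.-H. Chung, and Y. S. Han, ``Novel polynomial basis and its application to Reed--Solomon erasure codes,'' in \emph{Proc. FOCS}, 2014.
\bibitem{LAH} S.-J. Lin, T. Y. Al-Naffouri, and Y. S. Han, ``FFT algorithm for binary extension finite fields and its application to Reed--Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, 2016.
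\bibitem{TH} N. Tang and Y. S. Han, ``New decoding of Reed--Solomon codes based on FFT and modular approach,'' arXiv:2207.11079, 2022.
\bibitem{Jiang} Z. Jiang, H. Shi, Z. Huang, L. Song, B. Bai, G. Zhang, and H. Hou, ``Error correction decoding algorithms of RS codes based on an earlier termination algorithm to find the error locator polynomial,'' arXiv:2407.19484, 2024.
\bibitem{NST} V. Neiger, M. Safey El Din, and K. Tran, ``Refined complexity bounds for rational reconstruction and XGCD through Pad\'e approximants and Cauchy interpolants,'' arXiv:2609.21051, 2026.
\bibitem{Moenck} R. T. Moenck, ``Fast computation of GCDs,'' in \emph{Proc. STOC}, 1973.
\bibitem{BM} A. Borodin and R. Moenck, ``Fast modular transforms,'' \emph{J. Comput. Syst. Sci.}, vol.~8, 1974.
\bibitem{BGY} R. P. Brent, F. G. Gustavson, and D. Y. Y. Yun, ``Fast solution of Toeplitz systems of equations and computation of Pad\'e approximants,'' \emph{J. Algorithms}, vol.~1, 1980.
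\bibitem{Strassen} V. Strassen, ``Die Berechnungskomplexit\"at von elementarsymmetrischen Funktionen und von Interpolationskoeffizienten,'' \emph{Numer. Math.}, vol.~20, 1973.
\bibitem{vdH} J. van der Hoeven, ``Faster Chinese remaindering,'' HAL preprint, 2016.
\bibitem{OAI} OpenAI, ``An explicit power saving for the exact discrete Fourier transform,'' preprint, github.com/openai/math, 2026.
\bibitem{BGR} S. Bosch, U. G\"untzer, and R. Remmert, \emph{Non-Archimedean Analysis}. Springer, 1984.
\bibitem{Cantor} D. G. Cantor, ``On arithmetical algorithms over finite fields,'' \emph{J. Combin. Theory Ser. A}, vol.~50, 1989.
\bibitem{CC} D. V. Chudnovsky and G. V. Chudnovsky, ``Algebraic complexities and algebraic curves over finite fields,'' \emph{J. Complexity}, vol.~4, 1988.
\bibitem{GaSt} A. Garcia and H. Stichtenoth, ``A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vl\u{a}du\c{t} bound,'' \emph{Invent. Math.}, vol.~121, 1995.
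\bibitem{KSY} S. Kopparty, S. Saraf, and S. Yekhanin, ``High-rate codes with sublinear-time decoding,'' \emph{J. ACM}, vol.~61, 2014.
\bibitem{DLZ} I. Dinur, S. Liu, and R. Y. Zhang, ``New codes on high dimensional expanders,'' arXiv:2308.15563, 2023.
\bibitem{KT} S. Kopparty and I. Tamo, ``Algebraic expander codes,'' arXiv:2603.24788, 2026.
\bibitem{MR} V. B. Mehta and A. Ramanathan, ``Frobenius splitting and cohomology vanishing for Schubert varieties,'' \emph{Ann. of Math.}, vol.~122, 1985.
\bibitem{Spielman} D. A. Spielman, ``Linear-time encodable and decodable error-correcting codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~42, 1996.
\bibitem{BLS} A. Bostan, G. Lecerf, and \'E. Schost, ``Tellegen's principle into practice,'' in \emph{Proc. ISSAC}, 2003.
\bibitem{Bernstein} D. J. Bernstein, ``Scaled remainder trees,'' preprint, 2004.
\bibitem{BCS} P. B\"urgisser, M. Clausen, and M. A. Shokrollahi, \emph{Algebraic Complexity Theory}. Springer, 1997.
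\bibitem{vzGG} J. von zur Gathen and J. Gerhard, \emph{Modern Computer Algebra}, 3rd ed. Cambridge Univ. Press, 2013.
\bibitem{BL} B. Beckermann and G. Labahn, ``A uniform approach for the fast computation of matrix-type Pad\'e approximants,'' \emph{SIAM J. Matrix Anal. Appl.}, vol.~15, 1994.
\bibitem{GS} V. Guruswami and M. Sudan, ``Improved decoding of Reed--Solomon and algebraic-geometry codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~45, 1999.
\bibitem{Berlekamp} E. R. Berlekamp, ``Factoring polynomials over large finite fields,'' \emph{Math. Comp.}, vol.~24, 1970.
\bibitem{CJNSV} M. F. I. Chowdhury, C.-P. Jeannerod, V. Neiger, \'E. Schost, and G. Villard, ``Faster algorithms for multivariate interpolation with multiplicities and simultaneous polynomial approximations,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.
\end{thebibliography}
\end{document}
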